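\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\P{\mathbb P_{\mathbb C}}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The Ahlfors measure theorem in $\P^2$]{The Ahlfors measure theorem for Anosov subgroups of $PSL(3,\C)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an Anosov subgroup of $PSL(3,\C)$ which is dense in the real Zariski topology, let $\delta$ be its simple root critical exponent, and let $\Lambda(\Gamma)\subset\P^2$ be its limit set in the sense of Kulkarni. We prove that $\Lambda(\Gamma)$ has Lebesgue measure zero if $\delta\le 2$, and that it is the closure of its interior, with boundary of measure zero, if $\delta>2$. In particular, a nowhere dense limit set has measure zero. We also prove that the Hausdorff dimension of $\Lambda(\Gamma)$ is $\min\{4,2+\delta\}$.
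\end{abstract}

\maketitle

\section*{Introduction}

The limit set of a convex cocompact subgroup of $PSL(2,\C)$ is either the whole sphere or a set of measure zero, by a theorem of Ahlfors \cite{Ah}. Its Hausdorff dimension is the critical exponent of the group, by a theorem of Sullivan \cite{Su}. This article is about the corresponding statements in complex dimension two.

Barrera, Cano and Navarrete \cite{BCN} identified the set to which such statements should refer. If an infinite discrete group $\Gamma\subset PSL(3,\C)$ preserves no point and no line, then Kulkarni's limit set $\Lambda(\Gamma)$ is a union of complex lines, and its complement $\Omega(\Gamma)$ is both the equicontinuity set and the largest open set where the action is properly discontinuous. Thus $\Lambda(\Gamma)$ plays the part of the Julia set in the two-dimensional Sullivan dictionary (see \cite{BCNS,DKLZ}). Much less is known about its size. For instance, Cano and Seade ask how its Hausdorff dimension varies in analytic families \cite[Question 4]{CS}.

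Let $s_1(\gamma)\ge s_2(\gamma)\ge s_3(\gamma)$ be the singular values of $\gamma$. A finitely generated group $\Gamma\subset PSL(3,\C)$ is \emph{Anosov} if $s_1/s_2$ grows at least exponentially in the word length. These are the analogues of convex cocompact groups. We put
$$\delta=\delta(\Gamma)=\inf\Big\{s:\ \sum_{\gamma\in\Gamma}\big(s_2(\gamma)/s_1(\gamma)\big)^s<\infty\Big\}.$$
Zariski density always refers to $PSL(3,\C)$ as a \emph{real} algebraic group. Our main result is the following:

\begin{theorem}\label{main1}
Let $\Gamma\subset PSL(3,\C)$ be a Zariski dense Anosov group.
\begin{enumerate}
\item[a)] If $\delta\le2$, then $\Lambda(\Gamma)$ has Lebesgue measure zero.
\item[b)] If $\delta>2$, then $\Lambda(\Gamma)$ is the closure of its interior, and its boundary has Lebesgue measure zero.
\end{enumerate}
In particular, if $\Omega(\Gamma)$ is dense, then it has full measure.
\end{theorem}

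Case b) occurs with $\Omega(\Gamma)\neq\varnothing$ (Example \ref{example}). So the alternative ``null or everything'' has to be replaced by ``null or with interior''. Along the way we answer the question of Cano and Seade for these groups:

\begin{theorem}\label{main2}
If $\Gamma\subset PSL(3,\C)$ is a Zariski dense Anosov group, then
$$\dim_H\Lambda(\Gamma)=\min\{4,\,2+\delta\}.$$
\end{theorem}

Since $\delta$ is real analytic in analytic families \cite{BCLS,PS}, so is the dimension as long as it is smaller than $4$.

The upper bound in Theorem \ref{main2} follows from work of Pozzetti, Sambarino and Wienhard \cite{PSW}. The lower bound is a complex counterpart of the dimension formula of Li, Pan and Xu \cite{LPX} for $SL(3,\mathbb R)$; see \cite{LPZ} for self-affine sets. The main difficulty lies in the interior points. A dimension formula and Marstrand's projection theorem can give positive measure, but even self-similar sets of positive measure may have empty interior \cite{CJPPS,JX}. The closest result we know is the theorem of Moreira and Yoccoz \cite{MY} on Palis' conjecture, which produces intervals in differences of Cantor sets after a perturbation in an infinite-dimensional space. Here the group is given and may be rigid.

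In Section \ref{horseshoes} we pass to a free subsemigroup of $\Gamma$, whose limit lines are coded by infinite words. When $\delta>2$, exponentially many words of length $n$ may be compatible with a single point. In Section \ref{lines} we show that for \emph{every} point where their number is nearly maximal, a fixed proportion of their last letters is equidistributed in the sense of entropy. In Section \ref{interior} this turns an estimate in mean square into a uniform estimate, and yields a measure on $\Lambda(\Gamma)$ with continuous density. Section \ref{measure} treats the boundary and the case $\delta=2$.

Several ideas are borrowed. Local entropy averages and entropy growth under convolution come from Hochman and Shmerkin \cite{HS,Ho}, and the comparison of projections in two nearby directions from Wu \cite{Wu}. Lemma \ref{flat} is a simple case of $L^2$-flattening, as in Khalil \cite{Kh}. Lemma \ref{square} follows the almost orthogonality argument of Tsujii \cite{Ts}. The passage from almost every orbit to every orbit is in the spirit of \cite{BFLM}, and the case $\delta=2$ uses a maximality trick of Schief \cite{Sc}. The versions that we need are proved below.

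We do not treat groups which are not Zariski dense, such as subgroups of $PU(2,1)$, and we do not settle the Ahlfors problem for arbitrary finitely generated groups.

\section{Preliminaries and Notation.}

\subsection{Anosov Groups and their Limit Lines}
A flag is a pair $p=(\xi_p,\ell_p)$ of a point of $\P^2$ and a complex line through it. Two flags are transverse if neither point lies on the other line. Let $\Gamma$ be Zariski dense and Anosov. We use the following facts; see \cite{GW,KLP,BPS} for the first two.

\begin{enumerate}
\item[(A1)] $\Gamma$ is hyperbolic, and its boundary is identified with a compact set $X$ of pairwise transverse flags, on which $\Gamma$ acts minimally. Every sequence of distinct elements has a subsequence $\gamma_k$ with an attracting flag $q\in X$ and a repelling flag $p\in X$. This means that, locally uniformly, $\gamma_kz\to\xi_q$ for points $z\notin\ell_p$ and $\gamma_km\to\ell_q$ for lines $m\not\ni\xi_p$. The same holds for $\gamma_k^{-1}$ with $p,q$ exchanged.
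\item[(A2)] If $(\gamma_k^{-1})_{k\ge0}$ is a geodesic ray ending at $p$, then $p$ is the repelling flag of $\gamma_k$, and along a subsequence $\gamma_kp$ tends to a flag different from the attracting one. For vectors with $[e]\notin\ell_p$ and $[f]\in\ell_p$, the ratio $|\gamma_ke|/|\gamma_kf|$ tends to $\infty$. If $(\gamma_k^{-1})_{k\in\mathbb Z}$ is a geodesic from $q$ to $p$, then $\gamma_k(q,p)$ stays in a fixed compact set of transverse pairs, and for $[e]=\xi_q$ the ratio tends to $0$ as $k\to-\infty$.
\item[(A3)] $\Lambda(\Gamma)=\bigcup_{p\in X}\ell_p$; see \cite{BCN} and \cite[Theorem 2]{BCNS}.
\item[(A4)] The set $\{\ell_p:p\in X\}\subset(\P^2)^*$ has Hausdorff dimension at most $\delta$; see \cite{PSW}.
\end{enumerate}

\subsection{Entropy and Fourier Transforms}
Logarithms are in base $2$, and integer parts are omitted. We write $[z]_t$ for the dyadic cube of side $2^{-t}$ containing $z$; for $t<0$ this partition is trivial. Entropy and mutual information are denoted by $H$ and $I$. We write $\iota(Y|W)=-\log\Pr(Y|W)$ for the information function, whose mean is $H(Y|W)$.

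For variables depending on a large integer $n$, we say that $Z$ \emph{almost determines} $Y$ if $Y$ takes $2^{o(n)}$ values once $Z$ is known. If $(Z,W)$ almost determines $Y$, then $H(Z|W)\ge H(Y|W)-o(n)$. The same inequality holds for $\iota$ with probability tending to $1$.

For a probability $\sigma$ on $\C$ put $\hat\sigma(\xi)=\int e^{i\re(\xi y)}d\sigma(y)$. We use the inequalities
\begin{equation}\label{var}
1-|\hat\sigma(\xi)|\ge\tfrac15\Var_\sigma(\re\xi y)\quad\text{if }\ |\xi|\operatorname{diam}(\operatorname{supp}\sigma)\le3,
\end{equation}
\begin{equation}\label{esseen}
\sigma(B(x,r))\le Cr^2\int_{|\xi|\le1/r}|\hat\sigma(\xi)|\,d\xi .
\end{equation}
The first follows from $1-\cos x\ge x^2/5$ for $|x|\le 3$, and the second is Esseen's inequality.

\section{Projective Horseshoes.}\label{horseshoes}

We use affine coordinates $(x,y)=[x:1:y]$, and $\B$ is the closed unit bidisc. Suppose that $g=n^-dn^+$, where $d=\operatorname{diag}(d_1,d_2,d_3)$ and
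$$n^+=\begin{pmatrix}1&a&b\\0&1&u\\0&0&1\end{pmatrix},\qquad (n^-)^{-1}=\begin{pmatrix}1&0&0\\u'&1&0\\b'&a'&1\end{pmatrix}.$$
Put $\lambda=d_2/d_1$ and $\mu=d_3/d_2$. The relation $g(x,y)=(x',y')$ reads
\begin{equation}\label{cross}
x+a+by=\lambda x'\,\frac{1+uy}{1+u'x'},\qquad y'+a'+b'x'=\mu y\,\frac{1+u'x'}{1+uy}.
\end{equation}
Fix a small absolute constant $\eps_0$. Let $\A\subset PSL(3,\C)$ be a finite set such that
\begin{enumerate}
\item[(H1)] every element of $\A$ has this form, and its eight parameters have modulus at most $\eps_0$.
\end{enumerate}
For a word $w=w_1\dots w_k$ in $\A$ we put $g_w=w_k\cdots w_1$, and we index the parameters of $g_w$ by $w$.

\begin{lemma}\label{products}
The parameters of every word have modulus at most $2\eps_0$. The quotients $|\lambda_{ww'}/\lambda_w\lambda_{w'}|$ and $|\mu_{ww'}/\mu_w\mu_{w'}|$ lie in $[\frac12,2]$. Moreover,
\begin{equation}\label{box}
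n^+_{ww'}\in d_w^{-1}\mathcal N^+d_w\,n_w^+,\qquad n^-_{w'w}\in n^-_w\,d_w\,\mathcal N^-d_w^{-1},
\end{equation}
where $\mathcal N^\pm$ are the upper and lower unipotent matrices with entries bounded by $1$.
\end{lemma}

\begin{proof}
By induction on the length, $n^+_{w'}n^-_w=v^-d_0v^+$ with all three factors $O(\eps_0)$-close to the identity. Then
$$g_{ww'}=(n^-_{w'}d_{w'}v^-d_{w'}^{-1})\,(d_{w'}d_0d_w)\,(d_w^{-1}v^+d_wn_w^+).$$
If $w$ is a letter, the off-diagonal entries of the last factor are at most $\eps_0+O(\eps_0^2)$. The first factor is handled by taking $w'$ to be a letter.
\end{proof}

It follows that a right-infinite word $\omega$ has limit parameters $a,b,u$ and a line $\ell(\omega)=\{x+a+by=0\}$. Likewise a left-infinite word $\eta$ has a line $m(\eta)=\{y+a'+b'x=0\}$. We have $g_w\ell(w\omega)=\ell(\omega)$ and $g_wm(\eta)=m(\eta w)$. A line $y=\alpha+\beta x$ with $|\beta|\le\frac1{10}$ and $|\alpha|+|\beta|\le1$ is called \emph{horizontal}; the maps $g_w$ preserve this class.

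The \emph{strip} of $w$ is $S_w=\B\cap g_w^{-1}\B$. By \eqref{cross}, it is parametrized by $(x',y)\in\B$, and its sections $y=\text{const}$ are discs of radius comparable to $|\lambda_w|$. Solving for the intermediate point by contraction gives $S_{ww'}=S_w\cap g_w^{-1}S_{w'}$.

\begin{definition}
The set $\A$ is a \emph{horseshoe} if it satisfies (H1) and
\begin{enumerate}
\item[(H2)] the maps $\omega\mapsto\ell(\omega)$ and $\eta\mapsto m(\eta)$ are injective;
\item[(H3)] $\A$ generates a Zariski dense group.
\end{enumerate}
We put $h=\log|\A|$. We denote by $\chi$ and $\chi'$ the limits of $-\frac1k\E\log|\lambda_w|$ and $-\frac1k\E\log|\mu_w|$, for $w$ uniform in $\A^k$.
\end{definition}

By (H2) and compactness, if $\ell(\omega)$ and $\ell(\omega')$ are $r$-close, then $\omega$ and $\omega'$ share a prefix of length $C^{-1}\log(1/r)-C$. Inverting the letters and exchanging $x$ with $y$ gives the \emph{reversed} horseshoe, for which $\chi$ and $\chi'$ are exchanged.

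\begin{lemma}\label{exist}
Let $\Gamma$ be Zariski dense and Anosov, and let $0<s<\delta$. Then a conjugate of $\Gamma$ contains a horseshoe with $s\chi<h<s\chi'$. All its lines $\ell(\omega)$ are limit lines of that group.
\end{lemma}

\begin{proof}
The cone generated by the Jordan projections of $\Gamma$ has non-empty interior \cite{Be}. So, after conjugation, $\Gamma$ contains a diagonal element $g$ with $|\mu_g|<|\lambda_g|<1$.

For a subset of $\Gamma$ satisfying (H1), the limit of $n^+$ along $\omega$ encodes the repelling flag of $g_{\omega_1\dots\omega_k}$. This flag lies in $X$ and its line is $\ell(\omega)$. The same applies to $n^-$ and $m(\eta)$. A flag of $X$ is determined by its line. Hence (H2) holds as soon as the sets in \eqref{box}, which we call \emph{boxes}, are disjoint for distinct letters. We use two kinds of letters.

Let $\gamma_0=1,\gamma_1,\dots,\gamma_r$ be distinct generators of $\Gamma$. For Zariski generic $f,f'\in\Gamma$, the elements $f\gamma_if'$ have decompositions $n^-dn^+$ whose factors $n^+$ are distinct and non-trivial, and likewise for $n^-$. Fix a large $M_0$. The letters $g^{M_0}f\gamma_if'g^{M_0}$ satisfy (H1) and generate $\Gamma$. Their boxes are disjoint and miss the identity, as one sees by conjugating them by $g^{\pm M_0}$.

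Next fix $s<s'<\delta$. The quantities $\log(s_1/s_2)$ and $\log(s_2/s_3)$ are both comparable to word length, and inversion exchanges them. Hence there are arbitrarily large $T$ and $T'\in[T,CT]$ for which at least $2^{s'T}$ elements $\gamma$ satisfy $s_1/s_2\asymp2^T$ and $s_2/s_3\asymp2^{T'}$.

By Zariski density and compactness, any unitary matrix can be moved into a fixed compact set of matrices $n^-dn^+$ by multiplying it, on a prescribed side, by an element of a fixed finite subset of $\Gamma$. Apply this to the unitary factors in the Cartan decomposition of $\gamma$. We get $f_1\gamma f_2=n^-dn^+$ with $n^\pm$ bounded, $|\lambda|\asymp2^{-T}$ and $|\mu|\asymp2^{-T'}$.

Put $M=\eps T$ with $\eps$ small, and take the letters $g^Mf_1\gamma f_2g^M$. They have $|\lambda|\asymp2^{-T_1}$ and $|\mu|\asymp2^{-T_2}$, where $sT_1\le(s'-\eps)T$ and $T_2-T_1\ge\eps T/C$. Their boxes tend to the identity as $T\to\infty$. If the boxes of two such letters $A,A'$ meet, then $A'A^{-1}$ or $A^{-1}A'$ is bounded, because $d_Ad_{A'}^{-1}$ is bounded. By discreteness, a fixed proportion of these letters have disjoint boxes.

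We keep $2^{sT_1+\sqrt T}$ of them and add the letters of the first kind. Then $\chi=T_1+O(1)$ and $\chi'=T_2+O(1)$, which proves the lemma.
\end{proof}

From now until Section \ref{measure}, a horseshoe is fixed and constants may depend on it. For a word $v$ and a left-infinite word $\eta$, let $(x,y)$ be the point of $m(\eta)$ with $x+a_v+b_vy=0$, and put $Y_v(\eta)=y/(1+u_vy)$. Let $\sigma_v$ be the law of $Y_v$ when the letters of $\eta$ are independent and uniform.

\begin{lemma}\label{flat}
The following hold uniformly in $v$.
\begin{enumerate}
\item[1)] There is $\kappa>0$ such that $\sigma_v(B(x,r))\le Cr^\kappa$ for all $x$ and $r$.
\item[2)] For every $\kappa>0$ there are $\kappa',C>0$ with this property. If a measure $\Theta$ of mass at most $1$ on $\{|\xi|\le T\}$ gives mass at most $T^{-\kappa}$ to every unit disc, then $\int|\hat\sigma_v|\,d\Theta\le CT^{-\kappa'}$.
\end{enumerate}
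\end{lemma}

\begin{proof}
The triple $(a_v,b_v,u_v)$ ranges in a compact set. For no triple in this set is the law carried by a real line. Otherwise the lines $m(\eta)$ would have a proper, $\A$-invariant real Zariski closure, contrary to (H3). Hence $\Var(\re\xi Y_v)\ge|\xi|^2/C$.

Decomposing $n_v^+g_w$ gives $Y_v(\eta w)=\text{const}+\tilde\mu\,Y_{wv}(\eta)$ with $|\tilde\mu|\asymp|\mu_w|$. Condition on the shortest suffix $w$ with $|\tilde\mu\xi|\le1$ and apply \eqref{var}. We find $p>0$ such that $|\hat\sigma_v(\xi)|\le1-p$ for all $|\xi|\ge1$.

Let $M$ be large and choose $K=O(M)$ with $(1-p)^K\le4^{-M}$. Let $S$ be the sum of $K$ independent copies of $Y_v$. At stage $j$, reveal in each copy the shortest suffix with $|\tilde\mu|\le2^{-jM}$. This locates $S$ within $K2^{-jM}$ of a point $S_j$. Given stage $j$, by \eqref{esseen}, any disc of radius $3K2^{-(j+1)M}$ contains $S$ with probability at most $CK^24^{-M}$. If $|S-x|\le2^{-JM}$, then $|S_j-x|\le2K2^{-jM}$ for all $j\le J$. This has probability at most $(CK^24^{-M})^J$.

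So for each $\eps>0$ there is $K$ with $\sigma_v^{*K}(B(x,r))\le Cr^{2-\eps}$. This implies 1). By Plancherel's theorem it also implies $\int_{|\xi|\le T+1}|\hat\sigma_v|^{2K}\le CT^\eps$. Since $\hat\sigma_v$ is $1$-Lipschitz, $|\hat\sigma_v(\xi)|^{2K+2}\le C\int_{B(\xi,1)}|\hat\sigma_v|^{2K}$. Thus $\int|\hat\sigma_v|^{2K+2}d\Theta\le CT^{\eps-\kappa}$, and 2) follows from H\"older's inequality.
\end{proof}

\section{The Lines through a Point.}\label{lines}

We write $\omega_{i,l}=\omega_{i+1}\dots\omega_l$. The \emph{stationary orbit} is given by a uniform Bernoulli sequence $\omega\in\A^{\mathbb Z}$ and the points
$$z_k=m(\dots\omega_{k-1}\omega_k)\cap\ell(\omega_{k+1}\omega_{k+2}\dots),$$
which satisfy $z_k=\omega_k(z_{k-1})$. Let $\F_k$ be generated by $z_k$ and the letters $\omega_i$ with $i\le k$. We define the \emph{slice entropy}
$$c=H(\omega_1|\F_0).$$
Since $\F_k$ is generated by $\F_0$ and $\omega_{0,k}$, we have $H(\omega_{0,k}|\F_0)=ck$. The slice entropy of the reversed horseshoe is denoted by $c'$.

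A word is \emph{$\eps$-typical} if its length is at least $1/\eps$ and every word of length $L\le1/\eps$ occurs in it with frequency within $\eps$ of $|\A|^{-L}$. By Lemma \ref{products}, an $\eps$-typical word of length $k$ has $|\lambda_w|=2^{-(\chi+o(1))k}$ and $|\mu_w|=2^{-(\chi'+o(1))k}$ as $\eps\to0$.

\begin{lemma}\label{count}
For every $\eps>0$ there is $\eps'>0$ such that, for all $k$ and $R\ge1$, a ball of radius $R2^{-\chi k}$ meets at most $R^22^{(c+\eps)k}$ strips of $\eps'$-typical words of length $k$.
\end{lemma}

\begin{proof}
By comparing areas in a line $y=\text{const}$, it suffices to count the strips containing a given point $z$.

By martingale convergence, there are $L$ and a finite partition $\mathcal P$ of $\B$, with boundaries null for the law of $z_0$, such that $H(\omega_1|\omega_{-L,0},\mathcal P(z_0))<c+\eps/2$. Choose a strictly positive probability kernel $q$ with
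$$-\E\log q(\omega_1|\omega_{-L,0},\mathcal P(z_0))<c+\eps/2.$$
The word $\omega_{-M,M}$ confines $z_0$ to the set $g_{\omega_{-M,0}}S_{\omega_{-M,M}}$, whose diameter tends to $0$. For large $M$, the last inequality therefore persists if $-\log q$ is replaced by its supremum over this set. That supremum depends on finitely many letters.

Now start from $z$, choose $L$ letters uniformly, and choose each further letter according to $q$, using the previous letters and the current image of $z$. If $\eps'$ is small, every $\eps'$-typical word $w$ with $z\in S_w$ is produced with probability at least $2^{-(c+\eps)k}$.
\end{proof}

\begin{definition}
An \emph{orbit} of length $n$ is a pair $(z_0,\omega)$ with $\omega\in\A^n$ and $z_0\in S_\omega$. We put $z_k=g_{\omega_{0,k}}z_0$. For a random orbit, $\F_k$ is generated by $z_0$ and $\omega_{0,k}$. A sequence of random orbits, with $n\to\infty$, is \emph{extremal} if
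\begin{enumerate}
\item[(E1)] for some $\eps_n\to0$, all subwords of length at least $\eps_nn$ are $\eps_n$-typical;
\item[(E2)] $H(\omega|z_0)\ge cn-o(n)$.
\end{enumerate}
\end{definition}

For an extremal sequence, Lemma \ref{count} and the chain rule give, uniformly in $i\le l$,
\begin{equation}\label{extremal}
H(\omega_{i,l}|\F_i)=c(l-i)+o(n).
\end{equation}

We shall need to know that the possible futures of a point are spread in two real directions. Fix times $i<l$, and let $i\le j\le l$. Let $(1,-\beta_j')$ be the direction at $z_j$ obtained by pushing forward $(1,0)$ from $z_i$. Let $(-\beta_j,1)$ be obtained by pulling back $(0,1)$ from $z_l$. By \eqref{cross},
$$\beta_j=b_{\omega_{j,l}}+O(|\lambda_{\omega_{j,l}}|),\qquad\beta'_j=b'_{\omega_{i,j}}+O(|\mu_{\omega_{i,j}}|).$$
The \emph{slope} at time $j$ is $\varsigma_j=\beta_j/(1-\beta_j\beta_j')$. In the bases $(1,-\beta'_j),(0,1)$, the pulled back direction is $(-\varsigma_j,1)$ and the derivatives are triangular. Hence, for $k\le j$,
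\begin{equation}\label{slope}
\varsigma_k=\rho_{k,j}\,\varsigma_j+\text{const},\qquad|\rho_{k,j}|\asymp|\lambda_{\omega_{k,j}}\mu_{\omega_{k,j}}|,
\end{equation}
where both coefficients are $\F_j$-measurable. For the stationary orbit we take $i=-\infty$ and $l=\infty$. We call the time $j$ \emph{$p$-good} if $\Var(\re\zeta\varsigma_j\,|\,\F_j)\ge p|\zeta|^2$ for all $\zeta\in\C$.

\begin{lemma}\label{spread}
Assume $c>0$. For every $\beta>0$ there is $p>0$ with the following property. Consider an extremal sequence and intervals $J\subset(i,l)$ whose length, and distance to $i$ and $l$, are comparable to $n$. Then the expected number of times in $J$ which are not $p$-good is at most $\beta|J|+o(n)$.
\end{lemma}

\begin{proof}
We first treat the stationary orbit. Let $N(\omega)\subset\C$ be the real affine span of the law of $\varsigma_0$ given $\F_0$. By \eqref{slope}, $N(\omega)$ contains a translate of $\rho_{0,1}N(\text{shift}\,\omega)$. By ergodicity, $\dim N$ is almost surely constant.

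If $\dim N=0$, then the line $\ell(\omega_1\omega_2\dots)$ is $\F_0$-measurable. So is $\omega_1$ by (H2), contrary to $c>0$.

If $\dim N=1$, then the H\"older cocycle $(\rho_{0,1}/|\rho_{0,1}|)^2$ is a measurable coboundary. By Liv\v sic regularity \cite{PP}, it is a continuous coboundary, so $\rho$ is real along every periodic orbit. For the period $w$, this number is the quotient of the extreme eigenvalues of $g_w$. Hence the eigenvalues $t_1,t_2,t_3$ of every $g_w$ satisfy
$$\prod_{i\ne j,\ k\ne l}\big(t_i/t_j-\bar t_k/\bar t_l\big)=0.$$
This is a non-trivial real algebraic condition, contrary to (H3). So $\dim N=2$. For small $p$, the time $0$ is therefore $2p$-good with probability greater than $1-\beta/2$.

Now take an extremal sequence and $j$ uniform in $J$. It suffices to show that the conditional covariance of $\varsigma_j$ converges in law to the stationary one. Up to a uniformly small error, $\varsigma_j$ is a function of $\omega_{j-M,j+M}$ with $M$ large. Put $V=\omega_{j,j+M}$ and $Z=(\omega_{j-L,j},\mathcal P(z_j))$. Here $L\ge M$ and $\mathcal P$ are chosen, as in Lemma \ref{count}, so that $H(V|Z)<cM+\eps$ for the stationary orbit.

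By (E1), the law of $(Z,V)$ tends to the stationary law. By \eqref{extremal}, $H(V|j,\F_j)=cM+o(1)$. By Pinsker's inequality, the law of $V$ given $(j,\F_j)$ is then within $O(\sqrt\eps)$, in mean total variation, of the stationary law of $V$ given $Z$. The same is true for the stationary orbit itself. We conclude by letting $\eps\to0$ and $M\to\infty$.
\end{proof}

The next proposition is the core of the article. Suppose that a long piece of the word is known. If the point where the orbit enters this piece is not concentrated, and is nearly independent of the point where it exits, then the exit point is as spread as it can be.

\begin{proposition}\label{key}
Assume $c>0$, and let $0<\theta<\frac1{10}$ and $\kappa>0$. There is $\eps>0$ with the following property. Fix $0<\tau_1<\tau_2<1$, and let $\tau>0$ be small in terms of $\tau_1,\tau_2$. Put $i=\tau_1n$, $l=\tau_2n$, $t=\tau n$ and $W=\omega_{i,l}$. Suppose that an extremal sequence satisfies
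\begin{enumerate}
\item[1)] $I([z_i]_t;[z_l]_t\,|\,W)\le\eps t+o(n)$;
\item[2)] $\iota([z_i]_{\theta t}\,|\,W)\ge\kappa\theta t-o(n)$ with probability tending to $1$.
\end{enumerate}
Then $H([z_l]_t\,|\,W)\ge(2-10\theta)t-o(n)$, and
\begin{equation}\label{gain}
H(\omega_{l,l+t/\chi}\,|\,W)\ge(2-10\theta+c/\chi)\,t-o(n).
\end{equation}
\end{proposition}

\begin{proof}
The word $\omega_{i,l+t/\chi}$ almost determines $[z_l]_t$, which is $\F_l$-measurable. So \eqref{gain} follows from the first assertion and \eqref{extremal}. We prove the first assertion in five steps.

\emph{(a) Coordinates.} Choose $k$ with $\chi(l-k)=\chi'(k-i)$. Choose a deterministic $R=2^{-\chi(l-k)+o(n)}$ which exceeds $10|\lambda_{\omega_{k,l}}|$ and $10|\mu_{\omega_{i,k}}|$. As $\tau$ is small, $R\le2^{-2t}$ and $k+2t<l$. Let $a,b$ be the parameters of $\omega_{k,l}$ and $a',b'$ those of $\omega_{i,k}$. Writing $z_k=(x_k,y_k)$, put
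$$A=\frac{x_k+a+by_k}{R(1-bb')},\qquad B=\frac{y_k+a'+b'x_k}{R}.$$
Then $|A|,|B|\le1$ and
\begin{equation}\label{AB}
A=x_k/R+\varsigma(W)B+\text{const}(W),\qquad\varsigma(W)=\frac b{1-bb'}=\varsigma_k+O(R).
\end{equation}

The word $W$ determines $z_k$ up to $O(R)$. By \eqref{cross}, given $W$, the variables $[B]_{t'}$ and $[z_i]_{t'}$ almost determine each other for $t'\le t$. So do $[A]_t$ and $[z_l]_t$. We replace $A$ and $B$ by the centres of their cubes of side $2^{-t}$. We then know that $I(A;B|W)\le\eps t+o(n)$ and that 2) holds for $B$. We have to bound $H(A|W)$ from below.

\emph{(b) A Markov chain.} For $0\le d\le t$, let $j(d)$ be the first $j\ge k$ with $|\rho_{k,j}|\le2^{-d}$. This is a stopping time with values in $[k,k+t]$, and it equals $k+d/(\chi+\chi')+o(n)$. Each value is taken for boundedly many $d$.

We define orbits $O_0,\dots,O_K$, all with the given law. Given $O_r$, choose $d_r$ uniformly in $\{0,\dots,t\}$ and resample the orbit conditionally on $\F_{j(d_r)}$. Then resample the result conditionally on $(W,A)$, and call the outcome $O_{r+1}$. We write $W_r,A_r,B_r$ for the variables of $O_r$, and $\Delta_r=\varsigma(W_{r+1})-\varsigma(W_r)$.

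By \eqref{slope}, $|\Delta_r|\le2^{-d_r}$. Moreover, if $j(d_r)$ is $p$-good for $O_r$, then for large $n$
\begin{equation}\label{delta}
\E\big[(\re\zeta\Delta_r)^2\,\big|\,O_r,d_r\big]\ge C^{-1}p\,4^{-d_r}|\zeta|^2\qquad(\zeta\in\C).
\end{equation}

Let $\mathcal C$ consist of $A_0$ and all the $d_r$ and $W_r$. The first resampling preserves $x_k$ and $B$, and the second preserves $A$. So, by \eqref{AB}, $A_K$ differs from
$$S=\sum_{r<K}\Delta_rB_r$$
by a function of $\mathcal C$ and an error $O(K2^{-t})$. Therefore
\begin{equation}\label{AS}
H(A|W)\ge H([S]_t\,|\,\mathcal C)-O(\log K).
\end{equation}

\emph{(c) The $B_r$ are nearly independent.} Condition on the $d_r$ and on $(W_0,A_0)$, and reveal $B_0,W_1,B_1,\dots,B_{K-1},W_K$ in this order. Each $B_r$ contributes entropy at least $H(B|W,A)$. By \eqref{extremal}, each $W_{r+1}$ contributes at least $c(l-j_r)-o(n)$, where $j_r=k+d_r/(\chi+\chi')$.

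On the other hand, $W_r$ determines $z_j$ up to $2^{-\chi(l-j)+o(n)}$ for every $j\in[k,l]$. So Lemma \ref{count} gives $H(W_{r+1}|W_r)\le c(l-j_r)+o(n)$. Subtracting,
$$H(B_0,\dots,B_{K-1}\,|\,\mathcal C)\ge K\,H(B|W,A)-o(n).$$
Given $\mathcal C$, let $Q$ be the product over $r$ of the laws of $B$ conditioned on $W=W_r$. The mean relative entropy, with respect to $Q$, of the true conditional law of $(B_r)$ is
\begin{equation}\label{KL}
K\,H(B|W)-H(B_0,\dots,B_{K-1}\,|\,\mathcal C)\le K\eps t+o(n).
\end{equation}

\emph{(d) Each summand oscillates at every scale.} Put $v_q=4^q\Var(B\,|\,W,[B]_q)$, so that $0\le v_q\le1$. By Chebyshev's inequality, the entropy of $[B]_{q+L}$ on an atom of $(W,[B]_q)$ is at most $3+C_Lv_q$. Sum over $0\le q\le\theta t$. By the weak law for martingale differences, the sum of these entropies is at least $L\,\iota([B]_{\theta t}|W)-o(n)$, with probability tending to $1$. Taking $L\ge6/\kappa$, we find $\kappa_1=\kappa_1(\theta,\kappa)>0$ such that $\sum_{q\le\theta t}v_q\ge3\kappa_1t$ with probability tending to $1$.

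Let $M$ be a large constant, to be chosen later. We call an orbit \emph{good} if
\begin{itemize}
\item $\sum_{q\le\theta t}\E[v_{q+f}\,|\,W,[B]_q]\ge2\kappa_1t$ for each $0\le f<M$, and
\item $j(d)$ is $p$-good for all but $\kappa_1t$ values of $d$.
\end{itemize}
The first condition holds with probability tending to $1$, again by the weak law. By Lemma \ref{spread}, we can choose $p=p(\theta,\kappa)$ so that good orbits have probability at least $1-\theta$.

Fix a level $e$ with $\theta t\le e\le t-M$. Let $\varphi_r$ be the Fourier transform of the law of $B$ conditioned on $W=W_r$ and $[B]_{e-d_r}=[B_r]_{e-d_r}$. Let $2^{e+f}\le|\xi|\le2^{e+f+1}$ with $0\le f<M$. Split that law into cubes of level $e-d_r+f$ and apply \eqref{var} to each piece. Then average over $\Delta_r$ using \eqref{delta}, and over $d_r$. If $O_r$ is good, we obtain
$$\E\big[1-|\varphi_r(\xi\Delta_r)|\,\big|\,O_r\big]\ge\frac p{Ct}\sum_q\E[v_{q+f}\,|\,W,[B]_q]\ge p'.$$
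The sum runs over the $q\in[0,\theta t]$ for which $j(e-q)$ is $p$-good, and $p'=p\kappa_1/C$ does not depend on $M$.

Choose $K=O(M/p')$ with $(1-p')^{K/2}\le8^{-M}$. Let $\mathcal E$ be the event that at least half of $O_0,\dots,O_{K-1}$ are good. It has probability at least $1-2\theta$. By the Markov property,
$$\E\Big[1_{\mathcal E}\prod_{r<K}|\varphi_r(\xi\Delta_r)|\Big]\le8^{-M}\qquad\text{for }2^e\le|\xi|\le2^{e+M}.$$
Thus, outside an event of probability $2\theta+2^{-M}$, the product has average at most $4^{-M}$ on this annulus.

\emph{(e) Entropy of the sum.} Let $\G_e$ be generated by $\mathcal C$ and the $[B_r]_{e-d_r}$. It determines $S$ up to $O(K2^{-e})$. The product above is the Fourier transform of $S$ under $Q(\,\cdot\,|\G_e)$. Outside the exceptional event, \eqref{esseen} shows that $[S]_{e+M}$ has entropy at least $2M-O(1)$ under this law.

Let $\eps_e$ be the mean total variation distance, on $\G_{e+M}$, between $Q(\,\cdot\,|\G_e)$ and the true conditional law. Since $\G_{e+M}$ determines $S$ up to $O(K2^{-e-M})$, continuity of entropy gives
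$$H([S]_{e+M}\,|\,\G_e)\ge2M(1-2\theta-2^{-M})-O(M\eps_e+\log K).$$
The same bound holds for $H([S]_{e+M}\,|\,[S]_e,\mathcal C)$, because $H([S]_e|\G_e)=O(\log K)$.

We add these bounds over $e=\theta t,\theta t+M,\dots$. By \eqref{KL}, the chain rule and Pinsker's inequality, the average of the $\eps_e$ is $O(\sqrt{KM\eps})+o(1)$. Now take $M$ so large that $2^{-M}$ and $(\log K)/M$ are much smaller than $\theta$, and then take $\eps$ small. We get $H([S]_t|\mathcal C)\ge(2-10\theta)t-o(n)$, and \eqref{AS} completes the proof.
\end{proof}

\begin{theorem}\label{slice}
For every horseshoe, $c=\max\{0,h-2\chi\}$ and $c'=\max\{0,h-2\chi'\}$.
\end{theorem}

\begin{proof}
Lemma \ref{count}, applied to a ball containing $\B$, gives $c\ge h-2\chi$.

Suppose that $c>0$. By the ergodic theorem, the first $n$ letters of the stationary orbit satisfy (E1) with probability tending to $1$, if $\eps_n\to0$ slowly. Conditioning on this event changes entropies, and information functions in probability, by $o(n)$. So it gives an extremal sequence.

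Given $W$, the variables $[z_i]_t$ and $[z_l]_t$ are almost determined by $\omega_{0,i}$ and $\omega_{l,n}$. These words are independent before the conditioning, so hypothesis 1) of Proposition \ref{key} holds. Hypothesis 2) follows from Lemma \ref{flat} 1) with $v=W$. The left side of \eqref{gain} is at most $ht/\chi$. Letting $\theta\to0$, we get $c\le h-2\chi$. The formula for $c'$ follows by reversal.
\end{proof}

\begin{theorem}\label{last}
Assume $2\chi<h<2\chi'$. For a sequence of $n\to\infty$, let $\mathcal W_n$ be a set of at least $2^{cn-o(n)}$ words of length $n$ which satisfy (E1) and whose strips have a common point. Then, for $k\le cn/h$, the words of $\mathcal W_n$ have at least $2^{hk-o(n)}$ distinct suffixes of length $k$.
\end{theorem}

\begin{proof}
By Theorem \ref{slice}, $c=h-2\chi>0$ and $c'=0$. We may pass to subsequences. Let $\omega$ be uniform in $\mathcal W_n$.

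Classify the words by the integer parts of $\iota(\omega_{i,l})$, for $i/n$ and $l/n$ in a grid whose mesh tends to $0$ slowly. There are $2^{o(n)}$ classes, and we keep the largest one. This changes the information functions by $o(n)$ in probability. Hence we may assume that
$$\tfrac1n\,\iota(\omega_{\tau_1n,\tau_2n})\longrightarrow E(\tau_1,\tau_2)$$
in probability and in mean, where $E$ is a deterministic function, $h$-Lipschitz in each variable. The sequence is extremal, and $E(0,1)=c$.

Let $(\tau_1,\tau_2)$ be an interior point where $E$ is differentiable and $\partial_1E<0$. We claim that $\partial_2E=h$ there. We check the hypotheses of Proposition \ref{key} for small $\tau$.

Given $W$, the words $\omega_{i-t/\chi',i}$ and $\omega_{l,l+t/\chi}$ almost determine $[z_i]_t$ and $[z_l]_t$. Their conditional mutual information, divided by $n$, tends to a mixed second difference of $E$. This difference is $o(\tau)$ by differentiability, which gives 1).

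Since $c'=0$, Lemma \ref{count} for the reversed horseshoe shows that $[z_i]_{\theta t}$ almost determines $\omega_{i-\theta t/\chi',i}$. This gives 2) with $\kappa=|\partial_1E|/(2\chi')$. Now \eqref{gain} yields $\partial_2E\ge h-10\theta\chi$ for all small $\theta$, proving the claim.

The conditional entropy $E(\tau_1-\tau,\tau_2)-E(\tau_1,\tau_2)$ is non-increasing in $\tau_2$. So, by Rademacher's and Fubini's theorems, almost every $\tau_1$ with $\partial_1E(\tau_1,1)<0$ has $\partial_2E(\tau_1,\tau_2)=h$ for almost every $\tau_2>\tau_1$. For such $\tau_1$ we get $E(\tau_1,1)=h(1-\tau_1)$.

Since $E\le c$, this cannot happen for $\tau_1<1-c/h$. Therefore $E(\,\cdot\,,1)$ is constant on $[0,1-c/h]$. So the last $cn/h$ letters have entropy $cn-o(n)$, which is maximal. By subadditivity, every shorter suffix also has maximal entropy up to $o(n)$.
\end{proof}

\section{$\Lambda(\Gamma)$ has Interior Points.}\label{interior}

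Let $G_N\subset\A^N$ be the set of $\eps_N$-typical words, where $\eps_N\to0$ so slowly that $|G_N|\ge\frac12|\A|^N$ for large $N$. Give $G_N^{\mathbb N}$ the uniform Bernoulli measure. For a horizontal line $m$, let $x^m(\omega)$ be the abscissa of $m\cap\ell(\omega)$, and let $\nu^m$ be its law. We write $\nu^m_w$ for the part of $\nu^m$ coming from the words which begin with $w$.

Assume for now that $2\chi<h<2\chi'$. We consider sequences with $N\to\infty$ and $n/N\to\infty$. Concatenations of words of $G_N$ then satisfy (E1). Let $r=2^{-\chi n+o(n)}$, and let $w$ be such a concatenation, of length $k\le n$. Applying Lemma \ref{count} to the continuations of $w$ gives
\begin{equation}\label{upper}
\nu^m_w(B(x,r))\le2^{-hn+c(n-k)+o(n)}=r^2\,2^{-ck+o(n)},
\end{equation}
uniformly in $m,w,x$.

Fix a smooth, radial, compactly supported probability density $\phi$ on $\C$, and write $\phi_r=r^{-2}\phi(\cdot/r)$. Put
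$$\psi_r=\phi_r*\phi_r-\phi_{2r}*\phi_{2r}=(\phi_r-\phi_{2r})*(\phi_r+\phi_{2r}),\qquad f^m_r=\psi_r*\nu^m.$$
By \eqref{upper} with $k=0$, we have $|f_r^m|\le2^{o(n)}$. For the same reason, moving $x$, $r$ or the points $x^m(\omega)$ by at most $\eps r$, with $\eps\le\frac12$, changes $f^m_r(x)$ by at most $\eps2^{o(n)}$. We refer to this as \emph{stability}.

\begin{lemma}\label{square}
There is $\kappa>0$ such that, along any such sequence,
$$\E_\eta\|f^{m(\eta)}_r\|_2^2\le2^{-\kappa n+o(n)},$$
where the letters of $\eta$ are independent and uniform in $\A$.
\end{lemma}

\begin{proof}
Let $\tau>0$ be a small constant and let $k=(1-\tau)n+o(n)$ be a multiple of $N$. Put $R=2^{-\chi k}$ and $T=R/r$. Write $\eta=\eta'v$, where $v$ is the shortest suffix with $|\mu_v|\le R$, and condition on $v$. Then $|\mu_v|\asymp R$, and $|\lambda_v|\le R^{\kappa_0}$ for a constant $\kappa_0\in(0,1)$.

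Let $m_0=\{y+a_v'+b_v'x=0\}$ and $Y=Y_v(\eta')$. By \eqref{cross}, on $m(\eta)\cap\B$ we have
$$y+a'_v+b_v'x=\mu_v(1+u_v'x)\big(Y+O(|\lambda_v|)\big).$$
Intersecting with $\ell(\omega)=\{x+a+by=0\}$ gives
$$x^{m(\eta)}(\omega)=x^{m_0}(\omega)-\mu_vYq(\omega)+O(R^{1+\kappa_0}),\qquad q(\omega)=\frac{b\,(1+u'_vx^{m_0}(\omega))}{1-bb_v'}.$$

On the cylinder of a word $w\in G_N^{k/N}$, the functions $q$ and $x^{m_0}$ are within $R2^{o(n)}$ of constants $q_w$ and $x_w$. Put $f_w=\psi_r*\nu_w^{m_0}$. If $\tau$ is small, $R^{1+\kappa_0}/r$ is exponentially small in $n$. By stability, we may then replace $f_r^{m(\eta)}$ by $\sum_wf_w(\,\cdot+\mu_vYq_w)$.

Two terms of this sum have disjoint supports unless $|x_w-x_{w'}|\le R2^{o(n)}$. We write $w\sim w'$ for this relation. By Lemma \ref{count}, each $w$ has at most $2^{ck+o(n)}$ such neighbours. By Plancherel's theorem, the mean over $Y$ of the squared norm is at most
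$$C\sum_w\int|\hat f_w(\xi)|^2\sum_{w'\sim w}\big|\hat\sigma_v\big(\mu_v(q_w-q_{w'})\xi\big)\big|\,d\xi.$$
By \eqref{upper}, $\sum_w\|(\phi_r+\phi_{2r})*\nu_w^{m_0}\|_2^2\le2^{-ck+o(n)}$. So it suffices to show that
$$|\hat\phi(r\xi)-\hat\phi(2r\xi)|^2\cdot2^{-ck}\sum_{w'\sim w}\big|\hat\sigma_v\big(\mu_v(q_w-q_{w'})\xi\big)\big|$$
is exponentially small in $n$, uniformly in $w$ and $\xi$.

The first factor takes care of $|r\xi|\notin[T^{-1/2},T]$. For the remaining $\xi$ we have $T^{1/2}/C\le|\mu_v\xi|\le T^2$. Consider the $w'\sim w$ for which $\mu_v(q_w-q_{w'})\xi$ lies in a given unit disc. Their values $q_{w'}$ and $x_{w'}$ agree up to $O(T^{-1/2})$, and hence so do their lines. By (H2), they share a prefix of length $\kappa_2n$, for a constant $\kappa_2>0$. By Lemma \ref{count}, there are at most $2^{c(k-\kappa_2n)+o(n)}$ of them. Since $c>0$, Lemma \ref{flat} 2) finishes the proof.
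\end{proof}

\begin{theorem}\label{blender}
If a horseshoe satisfies $2\chi<h<2\chi'$, then the union of the lines $\ell(\omega)$ has non-empty interior.
\end{theorem}

\begin{proof}
For $|y|\le1$, let $m_y$ be the horizontal line of constant ordinate $y$. We claim that for some $N$ we have $|f_r^{m_y}(x)|\le r^{1/N}$ for all $x,y$ and all small $r$.

Granting this, the functions $\phi_r*\phi_r*\nu^{m_y}(x)$, which are continuous in $(x,y)$, converge uniformly along $r=2^{-j}$. Their limit $F(x,y)$ is continuous, and $F(\cdot,y)$ is the density of $\nu^{m_y}$. The non-empty open set $\{F>0,\ |y|<1\}$ is then covered by the lines $\ell(\omega)$.

Suppose that the claim fails. Then there is a sequence with $N\to\infty$, $n/N\to\infty$ and $r=2^{-\chi n+o(n)}$, and there are points $(x,y)$, such that $|f^{m_y}_r(x)|\ge2^{-o(n)}$. Write $n=k+n'$, where $k$ is a multiple of $N$ and $n'=cn/(4h)+o(n)$.

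For $w\in G_N^{k/N}$ put $m_w=g_wm_y$. By \eqref{cross}, $\nu^{m_y}_w$ is $|G_N|^{-k/N}$ times the image of $\nu^{m_w}$ under a M\"obius map $\Psi_w$. This map has bounded distortion on the unit disc, and $|\Psi_w'|\asymp|\lambda_w|$. At most $2^{ck+o(n)}$ words contribute to $f_r^{m_y}(x)$. For these, put
$$x_w=\Psi_w^{-1}(x),\qquad r_w=r/|\Psi_w'(x_w)|=2^{-\chi n'+o(n)}.$$
Linearizing $\Psi_w$ at $x_w$ and using \eqref{upper}, the contribution of $w$ is
$$2^{-ck+o(n)}\big(f^{m_w}_{r_w}(x_w)+O(r_w2^{o(n)})\big).$$
The bracket is at most $2^{o(n)}$ in modulus. Hence at least $2^{ck-o(n)}$ words $w$ satisfy
\begin{equation}\label{large}
|f^{m_w}_{r_w}(x_w)|\ge2^{-o(n)}.
\end{equation}

For such a word, $\nu^{m_w}(B(x_w,Cr_w))\ge r_w^22^{-o(n)}$. So $w$ has at least $2^{cn'-o(n)}$ continuations $w'$ of length $n'$ whose strips meet this disc in $m_w$. We obtain $2^{cn-o(n)}$ words $ww'$. The strip of each contains a disc of $m_y$ of radius $r2^{-o(n)}$, within distance $r2^{o(n)}$ of $x$. By comparing areas, $2^{cn-o(n)}$ of these strips have a common point.

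By Theorem \ref{last}, the words $ww'$ have at least $2^{3hn'-o(n)}$ distinct suffixes $vw'$ of length $3n'$. Here $v$ is the suffix of $w$ of length $2n'$. For every $\eta$, the lines $m_w$ and $m(\eta v)$ are at distance $O(|\mu_v|)$, which is exponentially smaller than $r_w$. By Lemma \ref{count}, the pair $(v,[x_w]_{\chi n'})$ therefore leaves at most $2^{cn'+o(n)}$ possibilities for $w'$. So the words satisfying \eqref{large} produce at least
$$2^{2hn'}\cdot2^{2\chi n'-o(n)}$$
such pairs. Up to a factor $2^{o(n)}$, this is the number of all pairs.

By stability, \eqref{large} persists if $m_w$ is replaced by any $m(\eta v)$, and if $x_w$ and $r_w$ are moved by $2^{-o(n)}r_w$. It follows that
$$\int\E_\eta\|f^{m(\eta)}_{r'}\|_2^2\,\frac{dr'}{r'}\ge2^{-o(n)},$$
where the integral is over a range $r'=2^{-\chi n'+o(n)}$. This contradicts Lemma \ref{square}, applied with $n'$ in place of $n$.
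\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The upper bound follows from (A3) and (A4). For the lower bound, let $0<s<\delta$ and take the horseshoe given by Lemma \ref{exist}. By Theorem \ref{slice}, $(h-c)/\chi\ge\min\{s,2\}$.

Given $\eps>0$, Lemma \ref{count} shows that $\nu^{m_y}(B(x,r))\le r^{\min\{s,2\}-\eps}$ for a large $N$, all $x,y$ and all small $r$. The measure $d\nu^{m_y}(x)\,dy$ is carried by $\Lambda(\Gamma)$. The mass distribution principle gives $\dim_H\Lambda(\Gamma)\ge2+\min\{s,2\}-\eps$.
\end{proof}

\section{The Measure of $\Lambda(\Gamma)$.}\label{measure}

In this section $\Gamma$ is Zariski dense and Anosov. A \emph{chart} is a pair $E=(e,f)$ of independent vectors, up to a common scalar. It parametrizes a line minus the point $[e]$ by $x\mapsto[f+xe]$. Its flag $q_E$ consists of $[e]$ and that line. Regarding $\ell_p$ as a unit covector, the coordinate of its intersection with the line is
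$$\pi_E(p)=-\ell_p(f)/\ell_p(e).$$
The \emph{zoom} of $E$ at $x$ with scale $r$ is the chart $(e,(f+xe)/r)$, whose coordinate is $(\pi_E-x)/r$.

\begin{lemma}\label{closed}
Every closed $\Gamma$-invariant proper subset $Z$ of $\Lambda(\Gamma)$ has measure zero.
\end{lemma}

\begin{proof}
Suppose not, and fix $q\in X$. Only one limit line passes through $\xi_q=[e]$. By Fubini's theorem, some other line through $\xi_q$ meets $Z$ in a set of positive area. Let $[f]\ne\xi_q$ be a density point of this set. It lies on some $\ell_p$ with $p\ne q$.

Let $\gamma_k^{-1}$ be a ray ending at $p$. By (A2), the numbers $r_k=|\gamma_kf|/|\gamma_ke|$ tend to $0$, and the charts $\gamma_k(e,f/r_k)$ subconverge to a chart. Since $[f]$ is a density point, the line of this chart lies in $Z$. This line misses some $\xi_{p'}$, so by (A1) its orbit accumulates on a limit line. By minimality, $Z=\Lambda(\Gamma)$.
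\end{proof}

A chart $E$ is \emph{adapted} if $q_E\in X$. In that case $\pi_E$ is continuous on $X\setminus\{q_E\}$. A \emph{pointed chart} is a pair $(E,p)$, where $p\in X$ is transverse to $q_E$ and $\pi_E(p)=0$.

\begin{lemma}\label{renorm}
Let $(E_j,p_j)$ be pointed charts. Suppose either that all of them are adapted, or that they are zooms of a fixed pointed chart $(E,p)$ with scales tending to $0$. Then there are $\gamma_j\in\Gamma$ such that $\gamma_j(E_j,p_j)$ subconverges to an adapted pointed chart $(E',p')$. In the second case, $\gamma_j$ has attracting flag $q_{E'}$ and repelling flag $p$.
\end{lemma}

\begin{proof}
Write $E_j=(e_j,f_j)$. Let $\gamma^{-1}$ run along a geodesic from $q_{E_j}$ to $p_j$ in the first case, and along a ray ending at $p$ in the second. The ratio $|\gamma e_j|/|\gamma f_j|$ changes by a bounded factor at each step. By (A2), we can stop when it is comparable to $1$, and the flags remain uniformly transverse.
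\end{proof}

\begin{proposition}\label{critical}
If $\delta=2$, then $\Lambda(\Gamma)$ has measure zero.
\end{proposition}

\begin{proof}
We use two facts from Patterson--Sullivan theory \cite{Qu,LO}. First, since $\delta=2$, there is a non-atomic probability $\nu$ with support $X$ such that
$$\nu(\gamma F)=\int_F\frac{|\gamma\xi_p|^2}{|\ell_p\circ\gamma^{-1}|^4}\,d\nu(p)$$
for all $\gamma\in\Gamma$ and Borel sets $F$. Here $\xi_p$ and $\ell_p$ are unit representatives and $\det\gamma=1$. Second, $\nu$-almost every $p$ is a Myrberg point. This means that for all distinct $q',p'\in X$ there is a sequence $\gamma_j$, with attracting flag $q'$ and repelling flag $p$, such that $\gamma_jp\to p'$.

For a chart $E=(e,f)$ put
$$d\nu_E(p)=|\ell_p(e)|^{-4}\,|\det(e,f,\xi_p)|^2\,d\nu(p),\qquad M_E=(\pi_E)_*\nu_E.$$
Then $\gamma_*\nu_E=\nu_{\gamma E}$, and a zoom with scale $r$ multiplies $\nu_E$ by $|r|^{-2}$. The map $E\mapsto M_E$ is $\Gamma$-invariant and lower semicontinuous. We denote area by $\mathcal L$ and the open unit disc by $D$. Assume that $\Lambda(\Gamma)$ has positive measure.

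\emph{(a) Bounded density.} By Lemma \ref{closed}, the points $\xi_p$ form a null set. As in that lemma, there is a chart $E$, on a line which is not a limit line, for which the values $\pi_E(p)$ with $p$ transverse to $q_E$ fill a set of positive area. The measure $M_E$ is locally finite. So at one of these values its zooms converge to a multiple of $\mathcal L$. Lemma \ref{renorm} gives an adapted $E'$ with $M_{E'}\le C\mathcal L$.

For any given constant, such an inequality is a closed invariant condition on $q_{E'}$. By minimality, there is $c_*\in(0,\infty)$ which, for \emph{every} adapted $E$, is the least constant with $M_E\le c_*\mathcal L$. From now on all charts are adapted. By Lemma \ref{renorm}, there is $c_0>0$ with $M_E(D)\ge2c_0$ for all pointed charts $(E,p)$.

\emph{(b) Properness.} Suppose that $E_j\to E$, $p_j\to q_E$, and $\pi_{E_j}(p_j)$ is bounded. Translate $E_j$ so that it is pointed at $p_j$, and apply Lemma \ref{renorm}. The elements $\gamma_j^{-1}$ send two uniformly separated flags towards $q_E$, so $q_E$ is their attracting flag. Hence, along a subsequence, there are compact sets $F_j\to q_E$ with
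$$\nu_{E_j}(F_j)\ge c_0,\qquad\pi_{E_j}(F_j)\subset\pi_{E_j}(p_j)+D.$$
For $E_j=E$ this contradicts $M_E\le c_*\mathcal L$. So every $\pi_E:X\setminus\{q_E\}\to\C$ is proper.

Let $\mathcal U$ be the set of charts with $M_E(2D)>c_*\mathcal L(2D)-c_0$. It is open, and it is non-empty by the choice of $c_*$. For $E\in\mathcal U$ we have $M_E(D)>0$. If $E_j\to E\in\mathcal U$, then the sets $\pi_{E_j}^{-1}(D)$ stay away from $q_E$. Otherwise the sets $F_j$ would give $M_{E_j}(2D)>c_*\mathcal L(2D)$. Consequently $M_{E_j}\to M_E$ on $D$.

\emph{(c) Constant density.} Fix a chart $E_0$ and a Myrberg point $p$ such that $\pi_{E_0}(p)$ is a Lebesgue point of $M_{E_0}$, with density $c_1\in(0,c_*]$. Every pointed chart is a limit of $\Gamma$-images of zooms of $E_0$ at this point, with complex scales tending to $0$. Every chart is a translate of a pointed one. So (b) gives
\begin{equation}\label{constant}
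M_E=c_1\mathcal L\ \text{ on }D,\qquad\text{for all }E\in\mathcal U.
\end{equation}

\emph{(d) Injectivity.} Fix $E\in\mathcal U$ and $x_0\in D$, and put $q=q_E$. Let $p_1,\dots,p_k$ be distinct points of $\pi_E^{-1}(x_0)$. Restrict $\nu_E$ to disjoint neighbourhoods of these points, project, and zoom at $x_0$ along a suitable sequence $r_j\to0$. We get limit measures $M_1,\dots,M_k$ with $\sum M_i\le c_*\mathcal L$. By Lemma \ref{renorm}, each $M_i$ dominates $M_{E_i}$ for some pointed chart $E_i$. In particular $k$ is bounded, and we may assume that the $p_i$ form the whole fibre.

Suppose that $k\ge2$. Choose affine coordinates in which $\ell_q=\{y=0\}$, $\ell_{p_1}=\{x=0\}$, the points $\xi_q$ and $\xi_{p_1}$ are at infinity, and $x$ restricts to the coordinate of $E$ minus $x_0$. Then $\ell_p=\{x=a(p)+b(p)y\}$ for $p\ne q$, where $a=\pi_E-x_0$. The numbers $b_i=b(p_i)$ are distinct.

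The coordinate $y$ on $\ell_{p_1}$ is a chart pointed at $q$. Apply Lemma \ref{renorm} to its zooms with scales $r_j$, and let $\Theta$ be the image of $\pi_{E'}$ for the limit chart $E'$. By (a), $\Theta$ has positive area. For each $\zeta\in\Theta$ there are flags $q_j\to q$ in $X$ with
$$\ell_{q_j}=\{y=r_j(\zeta+o(1))+o(1)\,x\}.$$
If $p\to p_i$ and $a(p)=O(r_j)$, then $\ell_p$ meets $\ell_{q_j}$ at the abscissa $a(p)+r_jb_i\zeta+o(r_j)$.

Apply \eqref{constant} to charts with flags $q_j$ converging to $E$, and rescale by $r_j$. By (b), only points tending to the fibre contribute. We find that the translates of the $M_i$ by $b_i\zeta$ add up to $c_1\mathcal L$.

Convolve with a Schwartz function whose Fourier transform has compact support. This gives bounded real analytic functions $F_i$ such that $\sum_iF_i(x-b_i\zeta)$ is constant on $\C\times\Theta$, and hence on $\C^2$. The $i$-th term is invariant under translations of $(x,\zeta)$ in the direction $(b_i,1)$. Taking differences in $k-1$ of these directions shows that each $F_i$ is a polynomial, hence a constant.

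So each $M_i$ is a multiple of $\mathcal L$. The multiple is at least $c_*$, because $M_i\ge M_{E_i}$. This contradicts $\sum M_i\le c_*\mathcal L$. Therefore $\pi_E:\pi_E^{-1}(D)\to D$ is injective. By (b) and \eqref{constant}, it is a homeomorphism.

\emph{(e) Holomorphy.} Let $p_j\to p$ in $\pi_E^{-1}(D)$, with $p_j\ne p$. Put $r_j=|\pi_E(p_j)-\pi_E(p)|$, and apply Lemma \ref{renorm} to the zooms of $E$ at $\pi_E(p)$ with scales $r_j$.

In each zoom, the preimage of the closed unit disc is connected. Since $\pi_{E'}$ is proper, the $\gamma_j$-images of these sets cannot approach $q_{E'}$. So $\gamma_jp_j$ subconverges to a flag $p''$ with $|\pi_{E'}(p'')|=1$, while $\pi_{E'}(p')=0$. Thus $\ell_{p'}\cap\ell_{p''}\notin\ell_{q_{E'}}$, and (A1) gives $\ell_p\cap\ell_{p_j}\to\xi_p$.

Since $\xi_p\notin\ell_q$, this says that the difference quotients of $b$ with respect to $a$ converge. So the limit lines form a complex curve in $(\P^2)^*$ near $\ell_p$, and by minimality near each of them. By Chow's theorem, $\Gamma$ preserves an algebraic curve. This contradicts Zariski density.
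\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
a) This follows from Theorem \ref{main2} when $\delta<2$, and from Proposition \ref{critical} when $\delta=2$.

b) By Lemma \ref{exist} with $s=2$ and Theorem \ref{blender}, $\Lambda(\Gamma)$ has interior points. The closure of the interior is invariant and has positive measure, so by Lemma \ref{closed} it is all of $\Lambda(\Gamma)$. The boundary is a proper closed invariant subset, so by the same lemma it has measure zero.
\end{proof}

\begin{example}\label{example}
Let $G\subset SL(2,\C)$ be a Schottky group of rank at least two, whose limit set has dimension $d$. Embed it in $SL(3,\C)$ as an upper left block. The image is Anosov with $\delta=2d$. Its limit lines form a cone over the limit set of $G$, of dimension $2+d$.

Small deformations are Anosov, and both $X$ and $\delta$ vary continuously \cite{GW,BCLS}. Since $G$ is free, the generic deformation $\Gamma$ is Zariski dense, and it has $\Omega(\Gamma)\ne\varnothing$. If $d<1$, the dimension of the union of the limit lines jumps from $2+d$ to nearly $2+2d$. If $d>1$, every small Zariski dense deformation turns the null cone into a proper subset of $\P^2$ which is the closure of its interior.
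\end{example}

\end{document}
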